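\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mass}[1]{\Vert #1 \Vert}
\newcommand{\disk}{\mathcal{D}}

\begin{document}

\title{Filling three-manifolds by sliding digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57Q20, 53C23, 57Q15}
\keywords{Quantitative cobordism, bounded geometry, triangulation, resolution of singularities}

\begin{abstract}
We show that a closed oriented $3$-manifold with a triangulation of bounded geometry and size $V$ bounds an oriented $4$-manifold with a triangulation of bounded geometry and size $O\big(V(\log V)^3/(\log\log V)^2\big)$. Gromov conjectured a linear bound, which we do not attain. The best bound we know of in the literature is $O(V^{1+\varepsilon})$.
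\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cobordism theory decides whether a manifold bounds, but its classical arguments say little about the size of the manifold that is bounded. Gromov \cite{Gro96, Gro99} conjectured that a null-cobordant manifold of bounded geometry has a filling of bounded geometry whose volume is at most a constant times its own. Dimension three is a natural testing ground. By Rokhlin's theorem \cite{Rok51} there is no obstruction to bounding, so the whole problem is one of size.

In this paper we reduce the possible loss in dimension three to less than the cube of a logarithm. We work with triangulations, and bounded geometry means a bound on the number of simplices at a vertex.

The idea is easiest to see on a single edge. Write a random word of $L$ digits in base $B$ at each endpoint, and cut the edge into $L$ pieces. A point traveling along the edge carries a word, which it changes from one label to the other by sliding a cut through the digits. On a tetrahedron there are four labels and three sliding cuts. This maps a subdivision of the manifold to a space of words, where its fundamental cycle is contracted by erasing one digit at a time. The resulting $4$-chain has about $VL^3$ simplices, with $L \approx \log V/\log B$.

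A large base makes this chain small, but it also makes it singular. The singularities along edges are cones on surfaces, and these can be removed at the cost of only one factor of $\log B$. The singularities at vertices are cones on $3$-manifolds of size polynomial in $B$, and we do not fill these one by one. When $B$ is a small power of $\log V$, almost all of them occur many times, and many copies of one manifold can be filled together at linear cost.

Writing $|K|$ for the number of simplices of $K$, we obtain the following.

\begin{theorem} \label{T: intro}
For every $D$ there is a constant $C$ with the following property. Let $M$ be a closed oriented triangulated $3$-manifold with $V$ simplices and at most $D$ simplices at each vertex. Then $M$, with its given triangulation, is the boundary of a compact oriented triangulated PL $4$-manifold $W$ with at most $C$ simplices at each vertex and
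\begin{equation*}
|W| \leq C\, V\, \frac{(\log V)^3}{(\log\log V)^2}.
\end{equation*}
\end{theorem}

Costantino and Thurston \cite{CT08} proved a quadratic bound for $3$-manifolds using shadows. Chambers, Dotterrer, Manin and Weinberger \cite{CDMW18} made Thom's argument quantitative and obtained the bound $O(V^{1+\varepsilon})$, for every $\varepsilon > 0$, for smooth manifolds of any dimension. Manin and Weinberger \cite{MW23} proved a corresponding almost linear bound for triangulations of bounded geometry, and theirs is the result closest to ours. For a recent account of the problem see \cite{Lim26}.

Several of our tools have well-known ancestors. Changing random labels digit by digit is the routing scheme of Valiant and Brebner \cite{VB81}, and sparse cones on graphs with logarithmic overhead appear in work on quantum codes \cite{YCHLW26}. Treating all small configurations of one type together is the ``four Russians'' device \cite{ADKF70}. Our bound for surfaces is a bounded geometry counterpart of the diameter estimates in \cite{RT13, DP19}. Our filling of many copies adapts the mitosis argument of Baumslag, Dyer and Heller \cite{BDH80}, which Cha \cite{Cha16} used for quantitative purposes. We give full proofs of the versions we need.

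Theorem~\ref{T: intro} falls short of Gromov's conjecture, and we prove no superlinear lower bound. We also do not treat higher dimensions. There the edges of the chain have links of dimension greater than two, so our bound for surfaces no longer suffices.

Section~\ref{S: chains} sets up chains with weights and fills surfaces. In Section~\ref{S: manifolds} we turn chains into manifolds and fill multiples. Section~\ref{S: digits} constructs and estimates the $4$-chain described above, and Section~\ref{S: main} assembles the filling.

\section{Bounded chains} \label{S: chains}

\subsection{Complexes and weights}

All manifolds are compact, oriented and piecewise linear, and they need not be connected. A \textbf{complex} is a finite PL ball complex, for instance a simplicial complex. Its \textbf{size} $|K|$ is its number of cells. The \textbf{degree} of a cell is the number of cells which contain it or are contained in it, and the degree of $K$ is the largest degree of a cell. For simplicial complexes, a bound on the degree is equivalent to a bound on the number of simplices at a vertex.

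The word \textbf{bounded}, and the notation $O(\cdot)$, refer to constants that depend only on the degree bound in the statement at hand. A constant is \textbf{absolute} if it depends on nothing.

A \textbf{chain} is an oriented simplicial chain with integer coefficients in the full simplex on an infinite set of vertices. Thus new vertices are always available, and a tuple with a repeated entry is zero. The fundamental cycle of a closed triangulated manifold $M$ is denoted by $[M]$.

\begin{definition}
The \textbf{mass} of a chain $c = \sum c_\sigma \sigma$ and its \textbf{weight} at a simplex $\tau$ are
\begin{equation*}
\mass{c} = \sum_\sigma |c_\sigma| \qquad \text{and} \qquad w_c(\tau) = \sum_{\sigma \supseteq \tau} |c_\sigma|.
\end{equation*}
A chain is \textbf{bounded} if its weights at all vertices are bounded.
\end{definition}

Given a map $f$ of vertex sets, order its domain and define the \textbf{prism} operator on increasing tuples by
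\begin{equation*}
P(v_0, \dots, v_d) = \sum_{i=0}^d (-1)^i (v_0, \dots, v_i, f(v_i), \dots, f(v_d)).
\end{equation*}
Then $\partial P + P \partial = f_* - \mathrm{id}$, and for a $d$-chain $z$ we have
\begin{equation} \label{E: prism}
\mass{Pz} \leq (d+1)\mass{z}, \qquad
w_{Pz}(v) \leq (d+1)\Big(w_z(v) + \sum_{f(u) = v} w_z(u)\Big).
\end{equation}
In particular, if $z$ is a bounded cycle and $f$ has bounded fibers, then $f_*z - z$ is the boundary of a bounded chain of mass $O(\mass{z})$.

\subsection{Circles and disks}

Suppose the vertices of a chain have been given positions on a circle of length $\mu$. We call the chain \textbf{$a$-short}, for $a \geq 1$, if its weights are at most $a$, each arc of length at most one contains at most $a$ vertices, and each simplex has its vertices in an arc of length at most $a$. If $\mu > 8a$, an $a$-short $1$-cycle has a winding number, obtained by realizing its edges as short arcs.

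\begin{lemma} \label{L: circle}
Let $z$ be an $a$-short cycle of dimension $1$ or $2$. If it has dimension $1$ and $\mu > 8a$, assume that its winding number is zero. Then $z$ bounds an $a'$-short chain of mass at most $a'(\mu+1)$, where $a'$ depends only on $a$.
\end{lemma}

\begin{proof}
If $\mu \leq 8a$, take the cone from a new vertex. Otherwise cut the circle into $\lfloor \mu/2a \rfloor \geq 4$ equal half-open arcs, put a new vertex in each, and let $f$ send each vertex of $z$ to the new vertex in its arc. A simplex of $z$ meets at most two arcs, which are consecutive, so $f_*z$ is a cycle on a polygon. It vanishes, by dimension or by the hypothesis on the winding number. Hence $z = -\partial Pz$.
\end{proof}

For a cyclically ordered set of vertices $\gamma = (x_0, \dots, x_{m-1})$, let $\ell(\gamma) = \sum_{i \in \Z/m} (x_i, x_{i+1})$. For $j \geq 1$ let $\gamma_j$ consist of new copies of those $x_i$, $0 \leq i < m$, with $i$ divisible by $2^j$, and let $\gamma_0 = \gamma$. Rounding down the index maps $\gamma_j$ onto $\gamma_{j+1}$, and $T_j = -P\ell(\gamma_j)$ has boundary $\ell(\gamma_j) - \ell(\gamma_{j+1})$. These chains vanish once $2^j \geq m$. We call
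\begin{equation*}
\disk(\gamma) = \sum_{j \geq 0} T_j
\end{equation*}
a \textbf{standard disk}. It is a bounded chain of mass $O(m)$ with boundary $\ell(\gamma)$. It depends on a starting point and on the new vertices. We always make one such choice for each cyclically ordered set, using different new vertices for different sets.

\begin{lemma} \label{L: disks}
Let $\gamma' \subseteq \gamma$ be non-empty, with each point of $\gamma'$ followed by a point of $\gamma'$ within four steps. Let $p \colon \gamma \to \gamma'$ send a point to the first point of $\gamma'$ at or after it, and let $P$ be the prism operator of $p$. Then the cycle
\begin{equation*}
\disk(\gamma) + P\ell(\gamma) - \disk(\gamma')
\end{equation*}
bounds a bounded chain of mass $O(m)$.
\end{lemma}

\begin{proof}
Place $x_i$ and all of its copies at $i \in \R/m\Z$, and write $\disk(\gamma') = \sum T_j'$. Measure length in units of $2^j$. Then $\ell(\gamma_j)$ and $\ell(\gamma'_j)$ are $a$-short for an absolute $a$, and both have winding number one when the circle is long. Lemma~\ref{L: circle} gives, for $j \geq 1$, a chain $U_j$ that is short in these units and has boundary $\ell(\gamma_j') - \ell(\gamma_j)$. We take $U_j = 0$ when $j \geq 1$ and $2^j \geq m$, and we set $U_0 = P\ell(\gamma)$.

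The cycle in the statement is the sum of the cycles $T_j - T_j' + U_j - U_{j+1}$. The $j$th of these is short in units of $2^j$, again with an absolute constant, so it bounds a bounded chain of mass $O(m2^{-j} + 1)$. Only $O(\log 2m)$ of them are non-zero, and each vertex is used for at most two values of $j$.
\end{proof}

\subsection{Surfaces}

Permutations act on the right. For a permutation $h$ of a finite set $Z$ of vertices, let $\ell(h)$ and $\disk(h)$ be the sums of $\ell(\gamma)$ and $\disk(\gamma)$ over its cycles. If $g$ is an involution of $Z$, possibly with fixed points, put
\begin{equation*}
[g|h] = \sum_{x \in Z} (x, xg, xgh), \qquad
\Sigma(g,h) = [g|h] - \disk(h) + \disk(gh).
\end{equation*}
Since $\sum_x (x, xg) = 0$, we have $\partial [g|h] = \ell(h) - \ell(gh)$. So $\Sigma(g,h)$ is a bounded cycle of mass $O(|Z|)$.

\begin{proposition} \label{P: surfaces}
If $F$ is a closed triangulated surface of bounded degree and size $n$, then $[F]$ bounds a bounded chain of mass $O(n \log 2n)$.
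\end{proposition}

\begin{proof}
We first show by induction on $j \geq 0$ that if $g$ moves at most $2^{j+1}$ points and $|Z| \leq 2^{j+2}$, then $\Sigma(g,h)$ bounds a bounded chain of mass $O((j+1)2^j)$, for any choice of standard disks. For $j = 0$ we take a cone.

For $j \geq 1$ write $g = g_1 g_2$, where $g_1$ and $g_2$ are involutions with disjoint supports of size at most $2^j$. Only the points moved by $g$ contribute to $[g|h]$, so $[g|h] = [g_2|h] + [g_1|g_2h]$ and
\begin{equation} \label{E: split}
\Sigma(g,h) = \Sigma(g_2, h) + \Sigma(g_1, g_2h).
\end{equation}

Let $\Sigma(r,s)$ be either summand, and let $S$ be the support of $r$. A cycle of $s$ that misses $S$ is also a cycle of $rs$ and contributes nothing, so we discard it. Along the other cycles of $s$, select every fourth point in each run of points outside $S$. Let $Z'$ consist of $S$ and the selected points, so that
\begin{equation*}
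|Z'| \leq 2^j + |Z|/4 \leq 2^{j+1}.
\end{equation*}
Let $s'$ be the first return map of $s$ to $Z'$. As $s$ and $rs$ agree outside $S$, they define the same map $p$ to the next point of $Z'$, and the first return map of $rs$ is $rs'$. Both return within four steps, and $p_*[r|s] = [r|s']$. The prism identity gives
\begin{equation*}
\Sigma(r,s') - \Sigma(r,s) = \partial P[r|s] + \big(\disk(s) + P\ell(s) - \disk(s')\big) - \big(\disk(rs) + P\ell(rs) - \disk(rs')\big).
\end{equation*}
By Lemma~\ref{L: disks}, the right side bounds a bounded chain of mass $O(2^j)$. One more prism moves $\Sigma(r,s')$ to a copy on new vertices.

Doing this for both terms of \eqref{E: split}, we obtain a chain of mass $O(2^j)$, with weights at most an absolute constant $a$, whose boundary is $\Sigma(g,h) - \Sigma_1 - \Sigma_2$. These three cycles have disjoint vertex sets, and the induction hypothesis applies to $\Sigma_1$ and $\Sigma_2$. Their fillings use only their own vertices and new ones. Each vertex is therefore used in at most two steps of the whole recursion, so the weights stay bounded. The mass is $O((j+1)2^j)$, as claimed.

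Now let $Z$ be the set of oriented edges of $F$. Let $g$ reverse each edge, and let $h$ send $(u,v)$ to $(v,w)$, where $(u,v,w)$ is a positively oriented triangle. The cycles of $h$ correspond to triangles, and those of $gh$ consist of the edges leaving a vertex. Let $f$ send $(u,v)$, and all of its copies in standard disks, to $u$. This map has bounded fibers and kills $[g|h]$ and $\disk(gh)$. It sends the disk of a cycle of $h$ to a $2$-chain on three vertices with boundary $\partial(u,v,w)$, that is, to $(u,v,w)$. Thus $f_*\Sigma(g,h) = -[F]$, and a prism finishes the proof.
\end{proof}

\section{From chains to manifolds} \label{S: manifolds}

\subsection{Fillings and collars}

A \textbf{filling} of a closed triangulated manifold $M$ is a triangulated manifold whose boundary is $M$ and is a full subcomplex. Fullness ensures that gluing a filling to another triangulated manifold gives a simplicial complex.

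We use two standard operations \cite{RS72}. A complex can be triangulated relative to a simplicial subcomplex by starring all other cells in order of increasing dimension, and the subcomplex is then full. If $K'$ subdivides $K$, the complex $K \times [0,1]$ with one end subdivided is a \textbf{collar} between $K$ and $K'$. When $K$ has bounded degree and each cell is cut into a bounded number of pieces, both operations give complexes of bounded degree and size $O(|K|)$.

Every closed oriented manifold of dimension $2$ or $3$ has a filling \cite{Rok51}. There are finitely many triangulations of bounded size, so these have fillings of bounded size.

\subsection{Resolving singularities}

We resolve a chain by replacing the cones on its links with manifolds, in the manner of Sullivan \cite{Sul71}. Permutohedra keep track of the corners, as in the work of Gaifullin \cite{Gai08}.

For a non-empty finite set $\rho$, let $\Pi_\rho$ be the permutohedron of dimension $|\rho| - 1$. Its faces are the products $\Pi_{\rho_1} \times \dots \times \Pi_{\rho_r}$ indexed by ordered partitions of $\rho$. In particular it has a facet $\Pi_\tau \times \Pi_{\rho \setminus \tau}$ for each non-empty $\tau \subsetneq \rho$, and the facets for $\tau$ and $\tau'$ meet only if these sets are nested.

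\begin{proposition} \label{P: resolution}
Let $d \in \{3,4\}$, let $M$ be a closed triangulated $(d-1)$-manifold of bounded degree, and let $c$ be a $d$-chain with $\partial c = [M]$. For each vertex $v$ of $c$, put $s_v = w_c(v)$ if $d = 3$ and $s_v = w_c(v) \log 2w_c(v)$ if $d = 4$.
\begin{enumerate}
\item There is a triangulated $d$-manifold of bounded degree and size $O(\sum_v s_v)$ whose boundary is the disjoint union of $M$ and closed manifolds $Q_v$ with $|Q_v| = O(s_v)$. If $v \notin M$, the degree of $Q_v$ is at most an absolute constant $D_0$.
\item If $c$ is bounded, then $M$ has a filling of bounded degree and size $O(\mass{c})$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $d$, part (2) follows from part (1), since the $Q_v$ then have bounded size. We prove (1) first for $d = 3$ and then for $d = 4$, by the same construction.

Let $o$ be a new vertex, and consider the cycle $\hat c = c - o * [M]$. Let $X$ be its support. By descending induction on the dimension of $\tau \in X$, we construct a closed manifold $L_\tau$ of dimension $d - \dim \tau - 1$ and, unless $\tau$ is a vertex, a manifold $N_\tau$ with boundary $L_\tau$. At the same time we construct the $d$-manifolds
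\begin{equation*}
W_k = \bigcup_{\dim \rho \geq k} \Pi_\rho \times N_\rho, \qquad d \geq k \geq 1.
\end{equation*}

If $\dim \tau = d$, then $N_\tau$ consists of $|\hat c_\tau|$ points, signed as $\hat c_\tau$ is. Suppose $W_k$ has been constructed, with boundary the union of the pieces
\begin{equation} \label{E: pieces}
\Pi_\tau \times \Pi_{\rho \setminus \tau} \times N_\rho, \qquad \tau \subset \rho, \quad \dim \tau < k \leq \dim \rho.
\end{equation}
Fix $\tau$ of dimension $k-1$. Two of its pieces, indexed by $\rho \subset \rho'$, are glued along
\begin{equation*}
\Pi_\tau \times \Pi_{\rho \setminus \tau} \times \Pi_{\rho' \setminus \rho} \times N_{\rho'}
\end{equation*}
by a map that preserves the first coordinate. So its pieces form a product $\Pi_\tau \times L_\tau$, where
\begin{equation*}
L_\tau = \bigcup_{\rho \supsetneq \tau} \Pi_{\rho \setminus \tau} \times N_\rho.
\end{equation*}
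The product of $L_\tau$ with the interior of $\Pi_\tau$ is open in $\partial W_k$, so $L_\tau$ is a closed oriented PL manifold. The products for different $\tau$ of dimension $k-1$ are disjoint. If $k > 1$, we choose $N_\tau$ and attach $\Pi_\tau \times N_\tau$ along $\Pi_\tau \times L_\tau$. This gives $W_{k-1}$, whose boundary is again described by \eqref{E: pieces}.

The choices are as follows. If $o \in \tau$, let $N_\tau$ be the cone on $L_\tau$. With these choices the formula for $L_\tau$ is the usual handle decomposition \cite{RS72} of the link of $\tau \setminus \{o\}$ in $M$, and it cuts each simplex of that link into a bounded number of cells. Hence $N_\tau$ is a ball of bounded size, and $L_o$ is a subdivision of $M$ with a bounded number of cells in each simplex.

If $o \notin \tau$, we proceed according to the dimension of $L_\tau$.
\begin{itemize}
\item If it is $0$, the signs of the points of $L_\tau$ sum to zero because $\hat c$ is a cycle. We join points of opposite sign by single edges.
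\item If it is $1$, we fill each circle with successive collars that merge its edges in pairs, until at most four edges remain, and then with one $2$-cell. This has bounded degree and size $O(|L_\tau|)$.
\item If it is $2$, then $d = 4$ and $\tau$ is an edge. We attach a collar to the barycentric subdivision of $L_\tau$ and fill that surface using Proposition~\ref{P: surfaces} and part (2) for $d = 3$. This has bounded degree and size $O(|L_\tau| \log 2|L_\tau|)$.
\end{itemize}
In these three cases $|L_\tau| = O(w_{\hat c}(\tau))$. For $v \neq o$ we have $w_{\hat c}(v) = O(w_c(v))$ and $\sum_{\rho \ni v} w_{\hat c}(\rho) = 2^d w_{\hat c}(v)$. Therefore $Q_v = L_v$ has size $O(s_v)$, and $|W_1| = O(\sum_v s_v)$.

There are at most four stages, so all degrees are bounded. The degree of $M$ enters only through simplices containing $o$. If $v \notin M$, no simplex of $X$ contains both $v$ and $o$, so the bound for $Q_v$ is absolute. Finally, attach a collar from $L_o$ to $M$, triangulate relative to $M$, and reverse the orientation if necessary.
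\end{proof}

\subsection{Multiples}

Two copies of a manifold with opposite orientations bound a cylinder. We need an equally efficient filling for copies that have the same orientation.

\begin{proposition} \label{P: multiples}
Let $Q$ be a closed triangulated $3$-manifold of bounded degree whose barycentric subdivision has $2k$ tetrahedra. Then the disjoint union of $k!$ copies of $Q$ has a filling of bounded degree and size $O(k \cdot k!)$.
\end{proposition}

\begin{proof}
Using collars, we may replace $Q$ by its barycentric subdivision, whose vertices are colored by $0,1,2,3$. Call a tetrahedron black or white according to whether the order of the colors gives its orientation. Crossing the face opposite to color $i$ is a bijection $a_i$ from the $k$ black tetrahedra to the $k$ white ones. The colors and shades define a map from $Q$ to the $3$-sphere $S$ obtained by doubling a tetrahedron.

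We define a second complex $R$ over $S$. Its black and white tetrahedra are the bijections from $\{1, \dots, k\}$ to the black and white tetrahedra of $Q$, respectively. We glue $\phi$ to $a_i \circ \phi$ along the face opposite to color $i$. Although $R$ need not be a manifold, it has a fundamental cycle. Evaluation at $j \in \{1, \dots, k\}$ is a map $e_j \colon R \to Q$ over $S$.

The complex $R$ has bounded degree. Indeed, the black tetrahedra at a vertex of color $i$ form an orbit of the group generated by the $a_{i'}^{-1} \circ a_{i''}$ with $i', i'' \neq i$. This group has two generators, and it acts faithfully on the black tetrahedra of $Q$ with orbits of size at most some bounded number $b$. It is therefore a quotient of the free group of rank two by the intersection of all subgroups of index at most $b$, so its order is bounded. Thus $Q \times R$ has bounded degree and size $O(k \cdot k!)$.

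Let $p$ be an interior point of the black cell of $S$. Fix, independently of $Q$, a triangulation of $S \times S$ that subdivides the product cells and contains $S \times p$, $p \times S$ and the diagonal $\Delta$ as subcomplexes. Pass to its barycentric subdivision, so that it lifts to a triangulation of $Q \times R$. By the K\"unneth formula there is a fixed simplicial chain $\beta$ with
\begin{equation*}
\partial \beta = [\Delta] - [S \times p] - [p \times S].
\end{equation*}

For a cell $q$ of $Q$ or $R$, let $\nu(q)$ be $1$ if $q$ is a tetrahedron, and otherwise the number of black tetrahedra containing $q$. The latter is also the number of white ones. If $s' \subseteq s$ are cells of $S$ and $q'$ lies over $s'$, then the numbers $\nu(q)$, for the cells $q \supseteq q'$ over $s$, sum to $\nu(q')$. We thus obtain a chain map $\mathrm{tr}$ by sending a simplex of $S \times S$ to the sum of its lifts, where a lift whose interior lies in the open cell $q \times r$ has coefficient $\nu(q)\nu(r)$. The chain $\mathrm{tr}(\beta)$ is bounded and has mass $O(k \cdot k!)$. Its boundary has three parts:
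\begin{itemize}
\item $\mathrm{tr}[S \times p]$ consists of $k!$ disjoint copies of a subdivision of $Q$;
\item $\mathrm{tr}[p \times S]$ consists of $k$ disjoint copies of a subdivision of $R$;
\item $\mathrm{tr}[\Delta]$ is the sum of the images of a subdivision of $R$ under the $k$ embeddings $(e_j, \mathrm{id})$.
\end{itemize}
The last assertion holds because every pair of tetrahedra of $Q$ and $R$ of the same shade is $(\phi(j), \phi)$ for exactly one $j$.

The second and third parts cancel through $k$ cylinders $R \times [0,1]$. We triangulate these by lifting a fixed triangulation of $S \times [0,1]$ that joins the two subdivisions of $S$. A point in the open cell $q \times r$ lies in at most $\nu(q)$ of the images in the third part, so the resulting chain is bounded and has mass $O(k \cdot k!)$. We now apply Proposition~\ref{P: resolution}(2) to the first part and add collars.
\end{proof}

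\section{Sliding digits} \label{S: digits}

In this section $M$ is a closed triangulated $3$-manifold of bounded degree. Let $M_1$ be its barycentric subdivision and $n$ the number of tetrahedra of $M_1$. We write each tetrahedron as $\sigma = (u_0, u_1, u_2, u_3)$ in the order of the colors, so that $[M_1] = \sum \epsilon_\sigma \sigma$ with $\epsilon_\sigma = \pm 1$. Tetrahedra that share a triangle have opposite signs, so
\begin{equation} \label{E: balance}
\sum_\sigma \epsilon_\sigma = 0.
\end{equation}
Fix an integer $B \geq 2$, define $m$ by $B^{m-1} < n \leq B^m$, and let $L$ be the power of two with $m \leq L < 2m$. No implied constant below depends on $B$.

\subsection{The chain}

Consider the simplex
\begin{equation*}
\Lambda = \{ t \in \R^3 \mid 0 \leq t_1 \leq t_2 \leq t_3 \leq L \},
\end{equation*}
and set $t_0 = 0$ and $t_4 = L$. The planes on which some $t_i - t_{i'}$ is an integer cut $\Lambda$ into $L^3$ \textbf{small tetrahedra}. This is the edgewise subdivision \cite{EG00}. Its vertex set $\Lambda^0$ consists of the integer points, of which there are at most $4L^3$, and each vertex lies in at most $24$ small tetrahedra. The vertices of a small tetrahedron can be ordered so that each is obtained from the previous one by increasing one coordinate by $1$.

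Identify each $\sigma$ with $\Lambda$ by giving $u_i$ the barycentric coordinate $(t_{i+1} - t_i)/L$. The subdivisions agree on common faces and define a triangulation $M_L$ of bounded degree with $nL^3$ tetrahedra. We denote its vertices by pairs $(\sigma, t)$ with $t \in \Lambda^0$. Each of $M_2, M_4, \dots, M_L$ cuts every tetrahedron of the previous triangulation into eight. Stacking collars therefore joins $M$ to $M_L$ by a cylinder of bounded degree and size $O(nL^3)$.

For each vertex $u$ of $M_1$ choose digits $\lambda_1(u), \dots, \lambda_m(u) \in \{1, \dots, B\}$, all independent and uniformly distributed. For $t \in \Lambda^0$ and $1 \leq a \leq m$, let $i(a,t)$ be the index $i$ with $t_i < a \leq t_{i+1}$.

\begin{definition}
For $0 \leq j \leq m$ let $Y_j = \Lambda^0 \times \{1, \dots, B\}^j$, regarded as disjoint sets of new vertices. The \textbf{digit map} $f_j$ from the vertices of $M_L$ to $Y_j$ is
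\begin{equation*}
f_j(\sigma, t) = \big(t,\, \lambda_1(u_{i(1,t)}), \dots, \lambda_j(u_{i(j,t)})\big).
\end{equation*}
We write $z_j = (f_j)_*[M_L]$.
\end{definition}

The digit map only uses those $u_i$ whose barycentric coordinate is positive, so it is well defined on common faces. Erasing the last digit maps $z_j$ to $z_{j-1}$, and $z_0 = 0$ by \eqref{E: balance}. Using the prisms of $f_m$ and of these erasures, we define
\begin{equation} \label{E: chain}
c = -P[M_L] - \sum_{j=1}^m Pz_j, \qquad \text{so that} \qquad \partial c = [M_L].
\end{equation}
By \eqref{E: prism}, the weights of $c$ at the vertices of $M_L$ are bounded.

\subsection{Estimates}

Write $\mass{z}_2^2$ for the sum of the squares of the coefficients of a chain $z$.

\begin{lemma} \label{L: variance}
For each $j$ there is a set of at most $L^3B^{j+3}$ tetrahedra on $Y_j$, with at most $24B^3$ at any vertex, that supports $z_j$ for every choice of digits. Moreover, $\E \mass{z_j}_2^2 = O(nL^3)$.
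\end{lemma}

\begin{proof}
Fix a small tetrahedron $\delta \subseteq \Lambda$. Let $I$ be the set of pairs $(a, i(a,t))$ with $a \leq j$ and $t$ a vertex of $\delta$. Increasing one coordinate of $t$ by $1$ changes $i(a,t)$ for at most one $a$, so $|I| \leq j+3$. The image of the copy of $\delta$ in $\sigma$ determines, and is determined by, the tuple
\begin{equation*}
\omega_\sigma = (\lambda_a(u_i))_{(a,i) \in I}.
\end{equation*}
Each vertex of the image determines $j$ entries of this tuple. This proves the first statement.

Up to sign, the coefficient of $z_j$ at the tetrahedron given by $\delta$ and $\omega$ is the sum of the $\epsilon_\sigma$ with $\omega_\sigma = \omega$. By \eqref{E: balance}, the expected sum over $\omega$ of the squares of these coefficients is
\begin{equation*}
\sum_{\sigma, \sigma'} \epsilon_\sigma \epsilon_{\sigma'} \Big( \Pr(\omega_\sigma = \omega_{\sigma'}) - B^{-|I|} \Big).
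\end{equation*}
If $\sigma$ and $\sigma'$ have no common vertex, their tuples are independent and uniform, and the term vanishes. There are $O(n)$ other terms, each of absolute value at most one. Summing over $\delta$ proves the second statement.
\end{proof}

Call a vertex of $Y_0 \cup \dots \cup Y_m$ \textbf{heavy} if its weight in $c$ exceeds $B^8$, and \textbf{light} otherwise.

\begin{proposition} \label{P: digits}
The digits can be chosen so that the chain \eqref{E: chain} satisfies
\begin{equation*}
\mass{c} = O(nL^3) \qquad \text{and} \qquad \sum_{y \text{ heavy}} w_c(y)^{5/4} = O(nL^3/B).
\end{equation*}
\end{proposition}

\begin{proof}
By Markov's inequality it is enough to prove both bounds in expectation. We always have $\mass{z_j} \leq nL^3$. Lemma~\ref{L: variance}, the Cauchy--Schwarz inequality and $B^{m-1} < n$ also give
\begin{equation*}
\E \mass{z_j} = O\big((L^3B^{j+3} \cdot nL^3)^{1/2}\big) = O\big(nL^3 B^{(j+4-m)/2}\big).
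\end{equation*}
We use the first bound for $j > m-4$ and the second for the other $j$. With \eqref{E: prism}, this gives $\E\mass{c} = O(nL^3)$.

We next claim that for every $j$,
\begin{equation} \label{E: second moment}
\E \sum_{y \in Y_j} w_c(y)^2 = O(B^4 nL^3).
\end{equation}
Suppose $j < m$. By \eqref{E: prism} and Lemma~\ref{L: variance}, $w_c(y)$ is at most four times a sum of at most $24B^3(1+B)$ absolute values of coefficients of $z_j$ and $z_{j+1}$. Each coefficient occurs for four vertices $y$. The claim follows from the Cauchy--Schwarz inequality and the same lemma.

Suppose $j = m$. For $y$ over $t \in \Lambda^0$, let $r(y)$ be the number of $\sigma$ with $f_m(\sigma,t) = y$. Then $w_c(y) = O(r(y))$. Two tetrahedra with no common vertex have the same image at $t$ with probability $B^{-m}$. Hence
\begin{equation*}
\E \sum_{y \in Y_m} r(y)^2 \leq |\Lambda^0| \big(O(n) + n^2B^{-m}\big) = O(nL^3),
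\end{equation*}
which completes the proof of \eqref{E: second moment}.

Let $H_j$ be the sum of $w_c(y)^{5/4}$ over the heavy vertices of $Y_j$. A heavy weight $w$ satisfies $w^{5/4} \leq B^{-6}w^2$, so $\E H_j = O(B^{-2}nL^3)$. On the other hand, the inequalities of H\"older and Jensen give
\begin{equation*}
\E H_j \leq \Big( \E \sum_{y \in Y_j} w_c(y)^2 \Big)^{5/8} |Y_j|^{3/8} = O\big(nL^3 B^{3 - 3(m-j)/8}\big),
\end{equation*}
since $|Y_j| \leq 4L^3B^j \leq 4nL^3B^{1-(m-j)}$. Using the first bound when $m - j < 16$ and the second otherwise, we find $\sum_j \E H_j = O(nL^3/B)$.
\end{proof}

\section{Filling theorem} \label{S: main}

\subsection{Statement}

We prove the main theorem in a form suited to induction, with separate control of the degrees on the boundary. For $x \geq 0$ put
\begin{equation*}
\psi(x) = x\, \frac{(\log(x+16))^3}{(\log\log(x+16))^2}.
\end{equation*}
The denominator is greater than one, so $\psi(x) \leq x (\log(x+16))^3$.

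\begin{theorem} \label{T: main}
Let $D \geq D_0$, where $D_0$ is the constant of Proposition~\ref{P: resolution}. There are constants $A$ and $C_1$ such that every closed oriented triangulated $3$-manifold $M$ of degree at most $D$ has a filling $W$ with the following properties:
\begin{enumerate}
\item $|W| \leq A\,\psi(|M|)$;
\item in $W$, the simplices of $M$ have degree at most $C_1$, and all simplices have degree at most $2C_1$.
\end{enumerate}
\end{theorem}

Theorem~\ref{T: intro} follows at once.

\subsection{Reduction to smaller manifolds}

The following proposition is the inductive step.

\begin{proposition} \label{P: step}
Let $M$ have bounded degree and sufficiently large size $V$. There is a triangulated $4$-manifold $U$ of bounded degree and size $O(\psi(V))$ whose boundary is the disjoint union of $M$, which is full in $U$, and closed manifolds $R_1, \dots, R_q$ of degree at most $D_0$, such that
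\begin{equation*}
|R_i| < V \quad \text{for all } i, \qquad \text{and} \qquad \sum_i \psi(|R_i|) \leq \tfrac12 \psi(V).
\end{equation*}
\end{proposition}

\begin{proof}
We apply Section~\ref{S: digits} with $B = \lfloor (\log V)^{1/10} \rfloor$. The number $n$ is within an absolute factor of $V$, so $L = O(\log V/\log\log V)$ and
\begin{equation} \label{E: budget}
nL^3 \log B = O(\psi(V)).
\end{equation}
Choose $c$ as in Proposition~\ref{P: digits}. Light vertices and vertices of $M_L$ have $\log 2w_c(v) = O(\log B)$, and at heavy vertices we use $w \log 2w = O(w^{5/4})$. Thus
\begin{equation*}
\sum_v w_c(v) \log 2w_c(v) = O(\mass{c} \log B) + O(nL^3/B) = O(\psi(V)).
\end{equation*}
Apply Proposition~\ref{P: resolution}(1) to $c$, and attach the cylinder from $M_L$ to $M$. We obtain a manifold of bounded degree and size $O(\psi(V))$ with boundary $M \sqcup \bigsqcup_v Q_v$, in which $M$ is full. We consider three kinds of vertices $v$.

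If $v \in M_L$, then $Q_v$ has bounded size, and we attach a filling of bounded size.

If $v$ is light, then $Q_v$ has degree at most $D_0$ and size at most $k_0 = O(B^8 \log B)$. Sort these manifolds by oriented simplicial isomorphism type. There are $\exp(O(k_0 \log k_0))$ types. For a type whose barycentric subdivision has $2k$ tetrahedra, we have $k \leq 12k_0$. Group its copies into batches of $k!$, with fewer than $k!$ left over, and fill each batch by Proposition~\ref{P: multiples}. These fillings have bounded degree and total size $O(\sum_v |Q_v|) = O(\psi(V))$.

Let $R_1$ be the union of all copies left over. Since
\begin{equation*}
k_0 \log k_0 = O\big((\log V)^{4/5} (\log\log V)^2\big) = o(\log V),
\end{equation*}
we have $|R_1| \leq \exp(O(k_0 \log k_0)) \leq V^{1/2}$ for large $V$. In particular, $\psi(|R_1|) = o(\psi(V))$.

If $v$ is heavy, we leave $Q_v$ unfilled. These are the manifolds $R_2, \dots, R_q$. Proposition~\ref{P: digits} gives $w_c(v) = O((nL^3)^{4/5})$, so each has size less than $V$ when $V$ is large. Also $\psi(|Q_v|) = O(w_c(v)^{5/4})$. By the same proposition and \eqref{E: budget},
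\begin{equation*}
\sum_{v \text{ heavy}} \psi(|Q_v|) = O(nL^3/B) = o(\psi(V)).
\end{equation*}
The fillings were attached along disjoint parts of the boundary, so the resulting manifold $U$ has bounded degree. It has all the stated properties once $V$ exceeds a constant depending only on the degree bound.
\end{proof}

\subsection{The proof of Theorem~\ref{T: main}}

Fix $D \geq D_0$. Let $V_0$ be such that Proposition~\ref{P: step} applies to all $M$ of degree at most $D$ and size $V > V_0$. Let $C_2$ be such that the manifold $U$ it provides has degree at most $C_2$ and size at most $C_2\psi(V)$. Choose a filling of each of the finitely many closed oriented triangulated $3$-manifolds of size at most $V_0$. Then choose $C_1 \geq C_2$ and $A \geq 2C_2$ so that these fillings satisfy (1) and (2).

We argue by induction on $V = |M|$, and may assume $V > V_0$. The manifolds $R_i$ of Proposition~\ref{P: step} have degree at most $D_0 \leq D$ and size less than $V$. So they have fillings $W_i$ satisfying (1) and (2), which we orient to match $U$. Let $W$ be the union of $U$ and the $W_i$. It is a filling of $M$, and
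\begin{equation*}
|W| \leq C_2 \psi(V) + A \sum_i \psi(|R_i|) \leq \big(C_2 + \tfrac12 A\big) \psi(V) \leq A\,\psi(V).
\end{equation*}
A simplex of some $R_i$ has degree at most $C_2 + C_1 \leq 2C_1$ in $W$. Every other simplex keeps the degree it had in $U$ or in $W_i$. In particular, the simplices of $M$ have degree at most $C_2 \leq C_1$.
\hfill\qedsymbol

\begin{thebibliography}{YCHLW26}

\bibitem[ADKF70]{ADKF70}
V.~L. Arlazarov, E.~A. Dinic, M.~A. Kronrod, and I.~A. Faradzev, \emph{On economical construction of the transitive closure of a directed graph}, Dokl. Akad. Nauk SSSR \textbf{194} (1970).

\bibitem[BDH80]{BDH80}
G.~Baumslag, E.~Dyer, and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra \textbf{16} (1980).

\bibitem[CDMW18]{CDMW18}
G.~R. Chambers, D.~Dotterrer, F.~Manin, and S.~Weinberger, \emph{Quantitative null-cobordism}, with an appendix by Manin and Weinberger, J. Amer. Math. Soc. \textbf{31} (2018).

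\bibitem[Cha16]{Cha16}
J.~C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. \textbf{69} (2016).

\bibitem[CT08]{CT08}
F.~Costantino and D.~Thurston, \emph{3-manifolds efficiently bound 4-manifolds}, J. Topol. \textbf{1} (2008).

\bibitem[DP19]{DP19}
V.~Disarlo and H.~Parlier, \emph{The geometry of flip graphs and mapping class groups}, Trans. Amer. Math. Soc. \textbf{372} (2019).

\bibitem[EG00]{EG00}
H.~Edelsbrunner and D.~R. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete Comput. Geom. \textbf{24} (2000).

\bibitem[Gai08]{Gai08}
A.~A. Gaifullin, \emph{The manifold of isospectral symmetric tridiagonal matrices and realization of cycles by aspherical manifolds}, Proc. Steklov Inst. Math. \textbf{263} (2008).

\bibitem[Gro96]{Gro96}
M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, in Functional Analysis on the Eve of the 21st Century, Vol.~II, Birkh\"auser, 1996.

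\bibitem[Gro99]{Gro99}
M.~Gromov, \emph{Quantitative homotopy theory}, in Prospects in Mathematics, Amer. Math. Soc., 1999.

\bibitem[Lim26]{Lim26}
G.~Lim, \emph{Quantitative asphericalization and Gromov's linear bordism problem}, arXiv:2609.25116.

\bibitem[MW23]{MW23}
F.~Manin and S.~Weinberger, \emph{Quantitative PL bordism}, arXiv preprint, 2023.

\bibitem[Rok51]{Rok51}
V.~A. Rokhlin, \emph{A three-dimensional manifold is the boundary of a four-dimensional one}, Dokl. Akad. Nauk SSSR \textbf{81} (1951).

\bibitem[RS72]{RS72}
C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

\bibitem[RT13]{RT13}
K.~Rafi and J.~Tao, \emph{The diameter of the thick part of moduli space and simultaneous Whitehead moves}, Duke Math. J. \textbf{162} (2013).

\bibitem[Sul71]{Sul71}
D.~Sullivan, \emph{Singularities in spaces}, in Proceedings of Liverpool Singularities Symposium II, Lecture Notes in Math. 209, Springer, 1971.

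\bibitem[VB81]{VB81}
L.~G. Valiant and G.~J. Brebner, \emph{Universal schemes for parallel communication}, in Proc. 13th ACM Symposium on Theory of Computing, 1981.

\bibitem[YCHLW26]{YCHLW26}
A.~C. Yuan, A.~Cowtan, Z.~He, T.-C. Lin, and D.~J. Williamson, \emph{Parsimonious quantum low-density parity-check code surgery}, arXiv:2603.05082.

\end{thebibliography}

\end{document}
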